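\documentclass[12pt]{article}
\usepackage{amsmath,amsfonts,amssymb,amsthm}
\usepackage[colorlinks,citecolor=blue,urlcolor=blue]{hyperref}

\newtheorem{proposition}{Proposition}[section]
\newtheorem{theorem}[proposition]{Theorem}
\newtheorem{lemma}[proposition]{Lemma}
\newtheorem{example}[proposition]{Example}

\newcommand{\md}{\mathrm{d}}
\newcommand{\I}{{\mathbf 1}}
\newcommand{\R}{{\mathbb R}}
\newcommand{\N}{{\mathbb N}}
\newcommand{\BP}{\mathbb{P}}
\newcommand{\BE}{\mathbb{E}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cI}{\mathcal{I}}
\DeclareMathOperator{\BV}{Var}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\dv}{div}
\numberwithin{equation}{section}

\begin{document}

\title{Minimal transports of stationary random measures in the plane:\\
asymptotic variance, hyperuniformity, and Poisson matchings}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
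\noindent
A transport is minimal if no finite rearrangement reduces its total length.
We show that a stationary minimal transport in the plane preserves the
asymptotic variance, unless it moves all mass in a single direction. Source and
destination have to satisfy a mild regularity condition, but no mixing or moment
assumption is imposed on the transport. If source and destination are
independent, then both must be hyperuniform. In fact they must have finite
Coulomb energy, and this condition is also sufficient. In particular, two
independent Poisson processes in the plane admit no stationary minimal matching.
This answers a question of Holroyd. It settles the critical exponent $p=1$
between the existence theorem of Holroyd, Janson and W\"astlund for $p<1$ and the
non-existence theorem of Huesmann, Mattesini and Otto for $p>1$. The answer is the
same for every strictly convex norm and is reversed for every other norm.
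Finally, we prove that in the shortest matching of two uniform samples in a
square only a vanishing fraction of the edges has a length comparable with the
distance between neighbouring points.
\end{abstract}

{\hypersetup{hidelinks}\tableofcontents}

\section{Introduction}\label{sec:intro}

Consider a stationary, locally square-integrable random measure $\Phi$ on $\R^2$
and write $B_r$ for the closed disc of radius $r$ around the origin. If the limit
\begin{align}\label{e:asvar}
\sigma^2_\Phi:=\lim_{r\to\infty}(\pi r^2)^{-1}\BV[\Phi(B_r)]
\end{align}
exists, it is called the {\em asymptotic variance} of $\Phi$, and $\Phi$ is
{\em hyperuniform} if it vanishes; see \cite{TS03,LR25}. Klatt, Last, Lotz and
Yogeshwaran \cite{KLLY25} proved that this number survives every invariant
transport that satisfies a two-point mixing condition, and they used this
persistence both to establish and to refute hyperuniformity. Their results were
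developed further in \cite{LK26}. Here we prove persistence for transports that
are defined by an optimality property, and we use it to show that certain optimal
transports do not exist.

Our motivation is a problem on Poisson matchings. Take two independent Poisson
processes of equal intensity in $\R^d$, one red and one blue. A perfect matching
between them is {\em $p$-minimal} if every finite set of its edges minimizes the
sum of the $p$-th powers of the lengths among all matchings of the same
endpoints. For $p=1$ it is simply called {\em minimal}. Holroyd \cite{Holroyd11}
showed that stationary minimal matchings exist for $d=1$ and for $d\ge3$, but not
in a strip, and he asked whether one exists in the plane. A minimal matching in
the plane has no crossing edges, which connects his question with one of Holroyd,
Pemantle, Peres and Schramm \cite{HPPS09}. Holroyd, Janson and W\"astlund
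\cite{HJW22} constructed stationary $p$-minimal matchings in the plane for $p<1$
and asked about $p\ge1$. Huesmann, Mattesini and Otto ruled them out for $p=2$
in \cite{HMO23} and for all $p\in(1,\infty)$ in \cite{HMO24}. Their proofs rest
on harmonic and $p$-harmonic approximation, which need a strictly convex cost.
To the best of our knowledge the original case $p=1$ has remained open.

We have two aims. The first is to answer Holroyd's question. The second is to
identify the property of the two processes on which the answer depends.

Our general result, Theorem \ref{t:main}, concerns a stationary minimal transport
from a {\em source} $\Phi$ to a {\em destination} $\Psi$. We exclude the
degenerate transports that move all mass in one direction. We also assume that
$\Phi$ and $\Psi$ are {\em regular}, a uniform integrability property of the two
marginal laws that follows, for instance, from integrable fourth cumulants. Then
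$\sigma^2_\Phi=\sigma^2_\Psi$ whenever both are finite. If $\Phi$ and $\Psi$ are
independent, then their Bartlett spectral measures must satisfy
\begin{align}\label{e:introenergy}
\int_{B_1}|k|^{-2}\,\hat\beta_\Phi(\md k)<\infty,\qquad
\int_{B_1}|k|^{-2}\,\hat\beta_\Psi(\md k)<\infty.
\end{align}
This is the condition of finite Coulomb energy, and it implies hyperuniformity.
Conditions of this kind are known to yield transports of finite cost
\cite{HL24,LRY24,BDG24}, while \cite{DFHL24,HL24} deduce hyperuniformity from a
finite second moment of the transport distance. In our setting the transport
distance need not even have a finite mean. Theorem \ref{t:criterion} shows that
\eqref{e:introenergy} is the exact condition for the existence of a stationary
minimal transport between a regular point process with a pair correlation
function and an independent regular random measure.

The plan of the proof is as follows. One compares the transport
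with an averaged version of itself and evaluates the difference by means of the
Bartlett spectral measure. A similar comparison appears in \cite{KLLY25}, where
the average is a Palm expectation and
the difference is controlled by mixing. No mixing is available for a hypothetical
minimal transport. We average in space, and we average the Kantorovich
potential of the transport. Minimality makes the resulting difference
non-negative. Its mean is, up to a bounded term, the covariance of one fixed
bounded random vector with the Coulomb field generated by $\Psi-\Phi$ in $B_r$.
If the Coulomb energy is infinite, this covariance is of smaller order than the
standard deviation of the field. On the other hand, the difference dominates the
flux of the transport, and the flux controls the field by the
Calder\'on--Zygmund inequality. For regular random measures these two facts are
incompatible with independence. The use of Coulomb fields in matching problems
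comes from \cite{CLPS14,AST19}. As in \cite{HMO23,HMO24}, the final contradiction
reflects the logarithmic divergence found by Ajtai, Koml\'os and Tusn\'ady
\cite{AKT84}, although their theorem is not used.

Two applications illustrate the general results. In the first, $\Phi$ and $\Psi$
are independent Poisson processes of equal intensity and lengths are measured in
an arbitrary norm on $\R^2$. Theorem \ref{t:poisson} states that
\begin{align}\label{e:intropoisson}
\text{a stationary minimal matching exists}\iff
\text{the norm is not strictly convex}.
\end{align}
For the Euclidean norm the answer to Holroyd's question is thus negative, even if
additional randomness is allowed. Together with \cite{HJW22,HMO24} this shows,
for $p\in(0,\infty)$, that a stationary $p$-minimal matching exists in the plane
if and only if $p<1$. We make no claim about non-stationary matchings or about the
limiting case $p=\infty$ of \cite{HJW22}.

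In the second application we place $n$ red and $n$ blue points independently and
uniformly in a square of area $n$ and match them with the least total length. The
average edge length is of order $\sqrt{\log n}$ by \cite{AKT84}. This would be
compatible with most edges having bounded length and a few being very long.
Theorem \ref{t:finite} excludes this: for every fixed $K$, the fraction of edges
of length at most $K$ tends to zero.

Section \ref{sec:prelim} collects what we need about transports, spectral
measures and potentials. Section \ref{sec:equal} contains the general theorems.
In Section \ref{sec:indep} we treat an independent source and destination and
prove \eqref{e:intropoisson}. Section \ref{sec:finite} deals with finite samples.
Invariant potentials are constructed in Appendix \ref{app:potential}.

\section{Preliminaries}\label{sec:prelim}

Throughout, $|\cdot|$ is the Euclidean norm, $\|\cdot\|$ is a fixed norm on $\R^2$
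and $\|\cdot\|_*$ is its dual. The norm is {\em strictly convex} if
$\|x+y\|=\|x\|+\|y\|$ and $y\ne0$ imply $x\in[0,\infty)y$. The term
{\em $1$-Lipschitz} refers to $\|\cdot\|$. We write $\lambda_2$ for Lebesgue
measure, $C:=[0,1]^2$, and $\nu(f):=\int f\,\md\nu$. The letter $c$ denotes
positive constants. They may depend on the norm and on the laws of the random
measures, but not on the parameters $r,n,t,\delta,K$ used below.

We fix a smooth radial probability density $\varphi$ supported in
$\{1/2\le|x|\le1\}$ and put $\varphi_r(x):=r^{-2}\varphi(x/r)$.

\subsection{Invariant random measures and transports}

We use the framework of \cite{KLLY25}; see also \cite{LP17}. The Borel probability
space $(\Omega,\mathcal A,\BP)$ carries a measurable flow $\{\theta_z:z\in\R^2\}$
that preserves $\BP$. Let $\cI$ be the $\sigma$-field of invariant events. By the
mean ergodic theorem, every $Z\in L^2(\BP)$ satisfies
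\begin{align}\label{e:ergodic}
\int\varphi_r(z)\,Z\circ\theta_z\,\md z\to\BE[Z\mid\cI]
\quad\text{in $L^2(\BP)$ as $r\to\infty$}.
\end{align}

A random measure $\Phi$ is {\em invariant} if
$\Phi(\theta_z\omega,B)=\Phi(\omega,B+z)$. An {\em invariant transport} from $\Phi$
to $\Psi$ is a random measure $T$ on $\R^2\times\R^2$ with marginals $\Phi$ and
$\Psi$ such that
$T(\theta_z\omega,B\times B')=T(\omega,(B+z)\times(B'+z))$. If $\Phi$ and $\Psi$
are simple point processes and $T$ is integer-valued, then $T$ is a (perfect)
{\em matching}. Any random transport whose law is invariant under diagonal shifts
becomes invariant on its canonical space. When we say that a
{\em stationary transport} from $\Phi$ to $\Psi$ exists, we mean that there is an
invariant transport, on some space, whose marginals have the joint law of
$(\Phi,\Psi)$. All sources and destinations are assumed to be locally
square-integrable, and we write
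\begin{align*}
\mu:=\Psi-\Phi.
\end{align*}

Let $h\ge0$ be measurable with $h(\theta_z\omega,x-z,y-z)=h(\omega,x,y)$. For
$t\in[0,1]$ and a Borel set $B$ we have the mass transport formula
\begin{align}\label{e:mtp}
\BE\int\I\{x+t(y-x)\in B\}\,h(x,y)\,T(\md(x,y))
=\lambda_2(B)\,\BE\int\I\{x\in C\}\,h(x,y)\,T(\md(x,y)).
\end{align}
To see this, insert $1=\int\I\{x\in C+z\}\,\md z$ on the left and shift by $z$.
For bounded $B$ the formula extends to bounded $h$ of either sign. Taking $t=1$ and
$h=\I_F$ with $F\in\cI$, we find that $\Phi$ and $\Psi$ have the same intensity,
and more precisely that
\begin{align}\label{e:neutral}
\BE[\mu(\varphi)\mid\cI]=0.
\end{align}

\subsection{The Bartlett spectral measure and the Coulomb field}

Let $\zeta$ be a locally square-integrable invariant random measure or a difference
of two such measures. With $\hat f(k):=\int f(x)e^{-i\langle k,x\rangle}\md x$,
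the {\em Bartlett spectral measure} $\hat\beta_\zeta$ is the measure that satisfies
\begin{align}\label{e:bartlett}
\BV[\zeta(f)]=(2\pi)^{-2}\int|\hat f|^2\,\md\hat\beta_\zeta
\end{align}
for all bounded measurable $f$ with bounded support. It is translation bounded;
see \cite[Section 4]{BF75} and \cite[Section 2.2]{KLLY25}. In particular
$\int_{|k|>1}|k|^{-3}\hat\beta_\zeta(\md k)<\infty$. The {\em (Coulomb) energy} of
$\zeta$ is
\begin{align*}
\cE(\zeta):=\int_{B_1}|k|^{-2}\,\hat\beta_\zeta(\md k)\in[0,\infty],
\end{align*}
where an atom at the origin contributes $\infty$. We shall use the standard bounds
\begin{align}\label{e:disc}
c^{-1}r^4\,\I\{|k|\le1/r\}\le|\widehat{\I_{B_r}}(k)|^2\le c\min\{r^4,r|k|^{-3}\}.
\end{align}

Put $a(t):=\int_{B_t}\varphi(x)\,\md x$ and define, for $r\ge2$, the vector field
\begin{align*}
\kappa_r(x):=\frac{x}{2\pi|x|^2}\big(a(|x|)-a(|x|/r)\big).
\end{align*}
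It is smooth and odd, it vanishes outside $\{1/2\le|x|\le r\}$, and it equals the
Coulomb field of a unit charge on $\{1\le|x|\le r/2\}$. Moreover,
\begin{align}\label{e:kappa}
\dv\kappa_r=\varphi-\varphi_r,\qquad
|\partial^\alpha\kappa_r(x)|\le c|x|^{-1-|\alpha|},\quad|\alpha|\le2.
\end{align}
Being radial, $\kappa_r$ is a gradient. Hence $\hat\kappa_r(0)=0$ and, for $k\neq 0$,
\begin{align}\label{e:kappahat}
\hat\kappa_r(k)=-\frac{ik}{|k|^2}\big(\hat\varphi(k)-\hat\varphi(rk)\big),\qquad
|\hat\kappa_r(k)|\le c\min\{r,|k|^{-1},|k|^{-2}\}.
\end{align}
The random vector $\zeta(\kappa_r)$ is centred, and we write
\begin{align*}
s_\zeta(r)^2:=\BE|\zeta(\kappa_r)|^2=(2\pi)^{-2}\int|\hat\kappa_r|^2\,\md\hat\beta_\zeta.
\end{align*}

\begin{lemma}\label{l:spectral}
The following statements hold as $r\to\infty$.
\begin{enumerate}
\item[{\rm (i)}] If $\cE(\zeta)<\infty$, then $\zeta(\kappa_r)$ converges in
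$L^2(\BP)$ and $\BV[\zeta(B_r)]=o(r^2)$. If $\cE(\zeta)=\infty$ and
$\hat\beta_\zeta(\{0\})=0$, then $s_\zeta(r)\to\infty$.
\item[{\rm (ii)}] If $s_\zeta(r)\to\infty$, then
$\BE[Z\zeta(\kappa_r)]=o(s_\zeta(r))$ for every $Z\in L^2(\BP)$.
\item[{\rm (iii)}] If $\BV[\zeta(B_r)]=O(r^2)$, then $s_\zeta(r)^2=O(\log r)$ and
\begin{align*}
\int_1^rt^{-3}\BV[\zeta(B_t)]\,\md t\le c\,(1+s_\zeta(r)^2).
\end{align*}
\end{enumerate}
\end{lemma}
\begin{proof}
(i) For $k\ne0$ we have $\hat\kappa_r(k)\to-ik\hat\varphi(k)/|k|^2$. Dominated
convergence and \eqref{e:kappahat} give the first claim, and Fatou's lemma gives
the last one. By \eqref{e:disc}, $r^{-2}|\widehat{\I_{B_r}}(k)|^2$ tends to zero for
$k\ne0$ and is at most $c\min\{|k|^{-2},|k|^{-3}\}$ for $r\ge1$. This yields the
second claim.

(ii) By \eqref{e:bartlett}, the linear functional
$\hat f\mapsto\BE[Z(\zeta(f)-\BE\zeta(f))]$ is bounded in the norm of
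$L^2(\hat\beta_\zeta)$. So it equals $\int g\hat f\,\md\hat\beta_\zeta$ for some
$g\in L^2(\hat\beta_\zeta)$. Split the integral at $|k|=\varepsilon$. The
Cauchy--Schwarz inequality and \eqref{e:kappahat} give
\begin{align*}
|\BE[Z\zeta(\kappa_r)]|\le
2\pi s_\zeta(r)\Big(\int_{0<|k|\le\varepsilon}|g|^2\,\md\hat\beta_\zeta\Big)^{1/2}+b_\varepsilon,
\end{align*}
where $b_\varepsilon<\infty$ does not depend on $r$. Divide by $s_\zeta(r)$, let
$r\to\infty$ and then $\varepsilon\to0$.

(iii) The lower bound in \eqref{e:disc} shows that
$\hat\beta_\zeta(B_\varepsilon)\le c\varepsilon^2$ for $\varepsilon\le1$. Therefore
\begin{align*}
I(r):=\int\min\{r^2,|k|^{-2},|k|^{-3}\}\,\hat\beta_\zeta(\md k)
\le c+2\int_{1/r}^1\varepsilon^{-3}\hat\beta_\zeta(B_\varepsilon)\,\md\varepsilon
=O(\log r),
\end{align*}
and $s_\zeta(r)^2\le cI(r)$ by \eqref{e:kappahat}. Choose $A\geq 1$ such that
$\hat\varphi\ge3/4$ on $B_{1/A}$ and $|\hat\varphi|\le1/4$ for $|k|\ge A$. On
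$\{A/r\le|k|\le1/A\}$ we have $|\hat\kappa_r(k)|\ge1/(2|k|)$, and the rest of the
plane contributes a bounded amount to $I(r)$. Hence $I(r)\le c(1+s_\zeta(r)^2)$.
Finally, the upper bound in \eqref{e:disc} gives
$\int_1^rt^{-3}|\widehat{\I_{B_t}}(k)|^2\md t\le c\min\{r^2,|k|^{-2},|k|^{-3}\}$.
Integrating against $\hat\beta_\zeta$ completes the proof.
\end{proof}

We call $\zeta$ {\em regular} if the random variables
$|\zeta(\kappa_r)|^2/(1+s_\zeta(r)^2)$, $r=2,3,\ldots$, are uniformly integrable.

\begin{example}\label{ex:regular}\rm
By Lemma \ref{l:spectral} (i), finite energy implies regularity. This covers
Lebesgue measure and the stationary lattice, whose spectral measures vanish near
the origin. Another sufficient condition is that the fourth cumulant of $\zeta(f)$
is at most $c\int f^4\,\md\lambda_2$ for all bounded $f$ with bounded support.
Indeed, $\sup_r\int|\kappa_r|^4\md\lambda_2<\infty$, so that then
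$\BE|\zeta(\kappa_r)|^4\le c(1+s_\zeta(r)^4)$. By H\"older's inequality, the
condition holds if the reduced fourth cumulant measure has finite total variation.
For a Poisson process of intensity $\gamma>0$ the cumulant equals
$\gamma\int f^4\md\lambda_2$ and the spectral measure is $\gamma\lambda_2$. So this
process is regular and has infinite energy.
\end{example}

\subsection{Minimal transports and their potentials}

A transport $T$ is {\em minimal} if, almost surely,
\begin{align}\label{e:minimal}
\sum_{i=1}^n\|y_i-x_i\|\le\sum_{i=1}^n\|y_{i+1}-x_i\|
\end{align}
for all $n\in\N$ and $(x_1,y_1),\ldots,(x_n,y_n)\in\supp T$, where $y_{n+1}:=y_1$.
Every permutation is a product of cycles, so for matchings this is the notion used
in the introduction. We call $T(\omega)$ {\em unidirectional} if there is a vector
$e\ne0$ such that $y-x\in[0,\infty)e$ for all $(x,y)\in\supp T(\omega)$.

A {\em potential} of $T$ is a $1$-Lipschitz function $u\colon\R^2\to\R$ with
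\begin{align}\label{e:potential}
u(y)-u(x)=\|y-x\|,\qquad(x,y)\in\supp T.
\end{align}
If a potential exists, then \eqref{e:minimal} holds. In particular, unidirectional
transports are minimal. An {\em invariant Lipschitz function} is a measurable
mapping $u\colon\Omega\times\R^2\to\R$ that is $1$-Lipschitz in its second
argument and satisfies
\begin{align}\label{e:cocycle}
u(\theta_z\omega,x)=u(\omega,x+z)-u(\omega,z),\qquad\omega\in\Omega,\ x,z\in\R^2.
\end{align}
The next result is proved in Appendix \ref{app:potential}.

\begin{proposition}\label{p:potential}
For every minimal invariant transport $T$ there is an invariant Lipschitz function
that is almost surely a potential of $T$.
\end{proposition}

Let $u$ be an invariant Lipschitz function. Let $G(\omega)$ be the gradient of
$u(\omega,\cdot)$ at the origin if it exists, and $G(\omega):=0$ otherwise. Then
$\|G\|_*\le1$ and $\nabla u(x)=G\circ\theta_x$ for almost every $x$. We define the
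{\em mean slope} and the {\em averages} of $u$ by
\begin{align*}
m:=\BE[G\mid\cI],\qquad u_r:=u*\varphi_r.
\end{align*}
The functions $u_r$ are smooth and $1$-Lipschitz, and $|u-u_r|\le cr$.

\begin{lemma}\label{l:slope}
Let $u$ be an invariant Lipschitz function.
\begin{enumerate}
\item[{\rm (i)}] For every $A>0$ we have
$\sup_{z\in B_{Ar}}\|\nabla u_r(z)-m\|_*\to0$ in probability as $r\to\infty$.
\item[{\rm (ii)}] Suppose that the norm is strictly convex. Almost surely on
$\{\|m\|_*=1\}$ there is a vector $e\ne0$ such that $u(y)-u(x)=\|y-x\|$ implies
$y-x\in[0,\infty)e$.
\end{enumerate}
\end{lemma}
\begin{proof}
(i) By \eqref{e:ergodic}, $\nabla u_r(0)\to m$ in $L^2(\BP)$. The law of
$\nabla u_r(rz)-m$ does not depend on $z$, so the same convergence holds for each
fixed $z$. The mappings $z\mapsto\nabla u_r(rz)$ have a Lipschitz constant that does
not depend on $r$ or $\omega$. It therefore suffices to consider a finite net in
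$B_A$.

(ii) On $F:=\{\|m\|_*=1\}$ let $e$ be the vector with $\|e\|=\langle m,e\rangle=1$.
It is unique by strict convexity, and it is $\cI$-measurable. We have
$\BE[\I_F(1-\langle G,e\rangle)]=0$ with a non-negative integrand. By stationarity
and Fubini's theorem, almost surely on $F$ we have $\langle\nabla u,e\rangle=1$
almost everywhere, and hence $u(y+e)=u(y)+1$ for all $y$. If now
$u(y)-u(x)=\|y-x\|$, then
\begin{align*}
\|y-x\|+\|e\|=u(y+e)-u(x)\le\|y-x+e\|,
\end{align*}
and the claim follows from strict convexity.
\end{proof}

\section{Equality of asymptotic variance}\label{sec:equal}

In this section the norm is strictly convex, and $T$ is a minimal invariant
transport from $\Phi$ to $\Psi$ such that
\begin{align}\label{e:notuni}
\BP(\text{$T$ is unidirectional})=0.
\end{align}
We first study the Coulomb field of $\mu=\Psi-\Phi$ without further assumptions.
We then add regularity and turn to asymptotic variances.

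\subsection{Comparing a potential with its average}

\begin{theorem}\label{t:field}
If $\cE(\mu)=\infty$, then $s_\mu(r)\to\infty$ and
\begin{align*}
\frac{\mu(\kappa_r)}{s_\mu(r)}\to0\quad\text{in probability as $r\to\infty$}.
\end{align*}
\end{theorem}

Let $u$ be the invariant potential from Proposition \ref{p:potential}. The proof
is based on the amount by which $u_r$ fails to be a potential, namely
\begin{align}\label{e:defect}
D(r):=\BE\int\I\{x\in C\}\big(\|y-x\|-u_r(y)+u_r(x)\big)\,T(\md(x,y)).
\end{align}
The integrand is non-negative. Our first lemma shows that $D(r)$ is finite, even if
the transport distance has infinite mean.

\begin{lemma}\label{l:defect}
For $r\ge2$ we have $D(r)\le c+\BE\langle G,\mu(\kappa_r)\rangle$.
\end{lemma}
\begin{proof}
The field $v_r:=u-u_r$ is bounded, and \eqref{e:cocycle} gives
$v_r(\theta_z\omega,x-z)=v_r(\omega,x)$. By \eqref{e:potential}, the bracket in
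\eqref{e:defect} equals $v_r(y)-v_r(x)$ on $\supp T$. Applying \eqref{e:mtp} with
$t=1$ and $h(x,y)=v_r(y)$, we obtain
\begin{align*}
D(r)=\BE\int_Cv_r\,\md\mu=\BE\int_Cv_1\,\md\mu+\BE\int_C(u_1-u_r)\,\md\mu.
\end{align*}
The first term on the right is at most $c$. By \eqref{e:kappa} and integration by
parts,
\begin{align}\label{e:parts}
u_1(x)-u_r(x)=\int\langle\nabla u(z),\kappa_r(x-z)\rangle\,\md z.
\end{align}
Insert $\nabla u(z)=G\circ\theta_z$ and shift by $z$. The second term becomes
\begin{align*}
\int\BE\Big[\int\I\{x+z\in C\}\langle G,\kappa_r(x)\rangle\,\mu(\md x)\Big]\md z
=\BE\langle G,\mu(\kappa_r)\rangle.
\end{align*}
Fubini's theorem applies because $G$ is bounded, $\kappa_r$ is bounded with
bounded support, and $\Phi$ and $\Psi$ have finite intensity.
\end{proof}

For the second lemma we recall the Calder\'on--Zygmund inequality; see
\cite[Chapter II, Section 2]{Stein70}. Let $H\colon\R^2\to\R$ be smooth with
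compact support, and suppose that $|\hat H|\le b$ and $|\nabla H(x)|\le b|x|^{-3}$.
Then every finite signed measure $\nu$ satisfies
\begin{align}\label{e:CZ}
\lambda_2(\{z:|H*\nu(z)|>t\})\le c_0\,b\,|\nu|(\R^2)/t,\qquad t>0,
\end{align}
with a universal constant $c_0$. The inequality is usually stated for functions.
To obtain \eqref{e:CZ}, apply it to $\nu*\varphi_\varepsilon$, let
$\varepsilon\to0$ and use Fatou's lemma.

\begin{lemma}\label{l:weak}
For $r\ge2$, $\delta\in(0,1)$ and $t>0$ we have
\begin{align*}
\BP(|\mu(\kappa_r)|>t)\le
\BP\Big(\sup_{z\in B_{2r}}\|\nabla u_r(z)\|_*>1-\delta\Big)+\frac{c\,D(r)}{\delta t}.
\end{align*}
\end{lemma}
\begin{proof}
Write $z_s:=x+s(y-x)$ and define
\begin{align*}
M:=\int\int_0^1\I\{z_s\in B_{2r}\}
\big(\|y-x\|-\langle\nabla u_r(z_s),y-x\rangle\big)\,\md s\,T(\md(x,y)).
\end{align*}
The bracket is non-negative, and its integral over $s$ is the bracket in
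\eqref{e:defect}. Applying \eqref{e:mtp} for each $s$ gives
\begin{align}\label{e:EM}
\BE M=\lambda_2(B_{2r})D(r)<\infty.
\end{align}
Let $F$ be the event that $M<\infty$ and $\|\nabla u_r\|_*\le1-\delta$ on $B_{2r}$.
On $F$ the bracket is at least $\delta\|y-x\|$ whenever $z_s\in B_{2r}$. Hence the
flux
\begin{align*}
J:=\int\int_0^1\I\{z_s\in\cdot\cap B_{2r}\}\,(y-x)\,\md s\,T(\md(x,y))
\end{align*}
is then a well-defined $\R^2$-valued measure of total variation at most $cM/\delta$.
For every smooth $f$ supported in $B_{2r}$ it satisfies
\begin{align*}
\mu(f)=\int(f(y)-f(x))\,T(\md(x,y))=\int\langle\nabla f,\md J\rangle.
\end{align*}
For $z\in B_r$ we may take for $f$ the components $\kappa_r^{i}(\cdot-z)$,
$i\in\{1,2\}$. The functions $H_{ij}:=\partial_j\kappa_r^i$ are even, so on $F$
\begin{align*}
\mu(\kappa^i_r)\circ\theta_z=\sum_{j=1}^2(H_{ij}*J_j)(z),\qquad z\in B_r.
\end{align*}
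By \eqref{e:kappa} and \eqref{e:kappahat} we have $|\nabla H_{ij}(x)|\le c|x|^{-3}$
and $|\hat H_{ij}|\le2$, uniformly in $r$. Therefore \eqref{e:CZ} shows that on $F$
\begin{align*}
\lambda_2(\{z\in B_r:|\mu(\kappa_r)\circ\theta_z|>t\})\le\frac{cM}{\delta t}.
\end{align*}
Outside $F$ we bound the left-hand side by $\lambda_2(B_r)$. By stationarity its
expectation equals $\lambda_2(B_r)\BP(|\mu(\kappa_r)|>t)$. The assertion now follows
from \eqref{e:EM}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:field}]
By \eqref{e:ergodic} and \eqref{e:neutral} we have $\mu(\varphi*\varphi_r)\to0$ in
$L^2(\BP)$. The variance of this random variable is at least
$(2\pi)^{-2}\hat\beta_\mu(\{0\})$, so $\hat\beta_\mu(\{0\})=0$. Lemma
\ref{l:spectral} (i) now gives $s_\mu(r)\to\infty$. Lemma \ref{l:spectral} (ii),
applied to the components of $G$, and Lemma \ref{l:defect} yield
\begin{align*}
D(r)=o(s_\mu(r)).
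\end{align*}
Fix $\varepsilon>0$ and use Lemma \ref{l:weak} with $t=\varepsilon s_\mu(r)$.
Together with Lemma \ref{l:slope} (i) it shows that
\begin{align*}
\limsup_{r\to\infty}\BP\big(|\mu(\kappa_r)|>\varepsilon s_\mu(r)\big)
\le\BP(\|m\|_*\ge1-\delta),\qquad\delta\in(0,1).
\end{align*}
As $\delta\to0$, the right-hand side tends to $\BP(\|m\|_*=1)$. This probability is
zero by Lemma \ref{l:slope} (ii), \eqref{e:potential} and \eqref{e:notuni}.
\end{proof}

\subsection{Persistence of the asymptotic variance}

\begin{theorem}\label{t:main}
Let the norm be strictly convex, and let $T$ be a minimal invariant transport from
$\Phi$ to $\Psi$ that satisfies \eqref{e:notuni}. Assume that $\Phi$ and $\Psi$ are
regular.
\begin{enumerate}
\item[{\rm (i)}] If $\sigma^2_\Phi$ and $\sigma^2_\Psi$ exist and are finite, then
$\sigma^2_\Phi=\sigma^2_\Psi$.
\item[{\rm (ii)}] If $\Phi$ and $\Psi$ are independent, then both have finite energy.
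In particular, both are hyperuniform.
\end{enumerate}
\end{theorem}
\begin{proof}
Let $r$ run through the integers and put $S(r):=1+s_\Phi(r)^2+s_\Psi(r)^2$. Then
$s_\mu(r)^2\le2S(r)$. By regularity, the random variables
$|\mu(\kappa_r)|^2/S(r)$ are uniformly integrable. If $\cE(\mu)=\infty$, they tend
to zero in probability by Theorem \ref{t:field}, and hence also in mean. So we have
the implication
\begin{align}\label{e:implication}
\cE(\mu)=\infty\quad\Longrightarrow\quad
s_\mu(r)\to\infty\ \text{ and }\ s_\mu(r)^2=o(S(r)).
\end{align}

(i) Here $S(r)=O(\log r)$ by Lemma \ref{l:spectral} (iii). If $\cE(\mu)<\infty$,
then $s_\mu(r)$ is bounded, and otherwise \eqref{e:implication} applies. In both
cases $s_\mu(r)^2=o(\log r)$. Since $\BV[\mu(B_t)]=O(t^2)$, Lemma \ref{l:spectral}
(iii) gives $\int_1^rt^{-3}\BV[\mu(B_t)]\,\md t=o(\log r)$. Therefore
$\liminf_{t\to\infty}t^{-2}\BV[\mu(B_t)]=0$. The assertion follows because the
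standard deviations of $\Phi(B_t)$ and $\Psi(B_t)$ differ by at most that of
$\mu(B_t)$.

(ii) By independence, $\hat\beta_\mu=\hat\beta_\Phi+\hat\beta_\Psi$ and
$S(r)=1+s_\mu(r)^2$. The right-hand side of \eqref{e:implication} is then
impossible. Hence $\cE(\Phi)+\cE(\Psi)=\cE(\mu)<\infty$, and hyperuniformity follows
from Lemma \ref{l:spectral} (i).
\end{proof}

\section{Independent source and destination}\label{sec:indep}

We now show that the necessary condition in Theorem \ref{t:main} (ii) is also
sufficient. Afterwards we specialize to Poisson processes.

\subsection{A criterion for existence}

A point process has a {\em pair correlation function} if its second factorial
moment measure is absolutely continuous. Such a process is simple.

\begin{theorem}\label{t:criterion}
Let the norm be strictly convex. Let $\Phi$ be a stationary point process that is
almost surely non-empty and has a pair correlation function. Let $\Psi$ be an
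independent stationary random measure with the same intensity. Assume that both are
regular. Then a stationary minimal transport from $\Phi$ to $\Psi$ exists if and
only if $\cE(\Phi)<\infty$ and $\cE(\Psi)<\infty$. If $\Psi$ is a simple point
process, the same criterion holds for stationary minimal matchings.
\end{theorem}

For necessity we only have to verify \eqref{e:notuni}.

\begin{lemma}\label{l:position}
Let $\Phi$ and $\Psi$ be as in Theorem \ref{t:criterion}. Almost surely there is no
vector $e\ne0$ such that $\Psi(x+\R e)>0$ for two distinct points $x\in\Phi$.
\end{lemma}
\begin{proof}
Condition on $\Psi$. It has countably many atoms, and its diffuse part charges at
most countably many lines. Almost surely no point of $\Phi$ lies on one of these
lines. So if $x\in\Phi$ and $\Psi(x+\R e)>0$, then $y-x\in\R e$ for some atom $y$.
For fixed $y,y'$ the set of all $(x,x')$ with $\det(y-x,y'-x')=0$ has Lebesgue
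measure zero. Since $\Phi$ has a pair correlation function, almost surely no pair of
distinct points of $\Phi$ lies in any of these countably many sets.
\end{proof}

Sufficiency is known in essence. Transports of finite cost are constructed under
closely related assumptions in \cite{HL24,LRY24,BDG24}, and the passage to a minimal
transport is a compactness argument as in \cite{Holroyd11,HS13}. We include a proof
of the version we need.

\begin{lemma}\label{l:existence}
Let $\Phi$ and $\Psi$ be invariant random measures with the same intensity $\gamma$
such that $\cE(\mu)<\infty$. Then there is a stationary minimal transport from $\Phi$
to $\Psi$. If both are simple point processes, it can be chosen to be a matching.
\end{lemma}
\begin{proof}
Let $W_n:=(0,n)^2$, and let $f$ be $1$-Lipschitz and zero outside $W_n$. Write
$f=(f-f*\varphi)+(f*\varphi-f*\varphi_r)+f*\varphi_r$ and treat the middle term as in
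\eqref{e:parts}. This gives
\begin{align*}
\mu(f)\le c\,(\Phi+\Psi)(W_n+B_1)
+c\int_{W_n}\big(|\mu(\kappa_r)|+n|\mu(\varphi_r)|\big)\circ\theta_z\,\md z.
\end{align*}
As $r\to\infty$, $s_\mu(r)$ stays bounded, and $\mu(\varphi_r)\to0$ in $L^2(\BP)$
because $\hat\beta_\mu(\{0\})=0$. Hence
\begin{align}\label{e:dual}
\BE\sup_f\mu(f)\le cn^2.
\end{align}

Let $b(x)$ be the $\|\cdot\|$-distance from $x$ to the complement of $W_n$, and
consider the pseudometric $d_n(x,y):=\min\{\|y-x\|,b(x)+b(y)\}$ on the closed square.
Restrict $\Phi$ and $\Psi$ to $W_n$ and equalize their masses by adding an atom at a
corner. Choose, in a measurable way, an optimal coupling of these two measures for
the cost $d_n$. For simple point processes choose an optimal assignment. By
Kantorovich--Rubinstein duality the optimal cost is at most $\sup_f\mu(f)$, and the
support of the coupling satisfies \eqref{e:minimal} with $d_n$ in place of the norm;
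see \cite[Chapter 5]{Villani09} for these facts. Let $T_n$ be the restriction of the
coupling to the pairs $x,y\in W_n$ with $\|y-x\|<b(x)+b(y)$. On $\supp T_n$ the cost
$d_n$ equals the distance in norm, and elsewhere it is not larger. So $T_n$ satisfies
\eqref{e:minimal}. Any pair with $b(x)>K$ and $d_n(x,y)\le K$ is retained. By
\eqref{e:dual} and Markov's inequality,
\begin{align}\label{e:retained}
\BE\,T_n(\{(x,y):b(x)>K,\ \|y-x\|\le K\})\ge\gamma\lambda_2(\{b>K\})-cn^2/K.
\end{align}

Shift $(\Phi,\Psi,T_n)$ by an independent uniform point of $W_n$. The shifted triples
are tight in the vague topology. A further fixed shift changes their law by $o(1)$ in
total variation, so any subsequential limit $(\Phi,\Psi,T)$ is stationary. Its first
two components have the original joint law. Property \eqref{e:minimal} passes to the
limit, and the marginals of $T$ are dominated by $\Phi$ and $\Psi$. For large $K$ we
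apply the portmanteau theorem to the compact set $\{x\in C,\|y-x\|\le K\}$. Its mass is
bounded by $\Phi(C)$ and hence uniformly integrable, so \eqref{e:retained} shows that
the first marginal of $T$ has intensity at least $\gamma-c/K$. Both marginals therefore
have intensity $\gamma$, and they equal $\Phi$ and $\Psi$. If all $T_n$ are
integer-valued, so is $T$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:criterion}]
If a transport from $\Phi$ to $\Psi$ is unidirectional with vector $e$, then
$\Psi(x+\R e)>0$ for every $x\in\Phi$. As $\Phi$ has infinitely many points, Lemma
\ref{l:position} gives \eqref{e:notuni}, and necessity follows from Theorem
\ref{t:main} (ii). Sufficiency follows from Lemma \ref{l:existence}, since
$\cE(\mu)=\cE(\Phi)+\cE(\Psi)$.
\end{proof}

\subsection{Poisson processes}

\begin{theorem}\label{t:poisson}
Let $\Phi$ and $\Psi$ be independent stationary Poisson processes on $\R^2$ with the
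same positive intensity. A stationary minimal matching of $\Phi$ and $\Psi$ exists if
and only if the norm is not strictly convex. In particular, none exists for the
Euclidean norm.
\end{theorem}
\begin{proof}
For a strictly convex norm the assertion follows from Theorem \ref{t:criterion} and
Example \ref{ex:regular}.

Otherwise the unit circle of the norm contains a segment. So there are a vector $w$
with $\|w\|_*=1$ and a non-empty open convex cone $V$ on which
$\|z\|=\langle w,z\rangle$. Any matching whose edges $(x,y)$ all satisfy $y-x\in V$
has the potential $\langle w,\cdot\rangle$ and is therefore minimal. We construct such
a matching as a factor of $(\Phi,\Psi)$.

Let $D_1,D_2,\ldots$ be the open discs in $V$ with rational centre and radius. Call
$(x,y)\in\Phi\times\Psi$ an {\em $n$-pair} if $y$ is the only point of $\Psi$ in
$x+D_n$ and $x$ is the only point of $\Phi$ in $y-D_n$. Distinct $n$-pairs are
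disjoint. At stage $n$ we match all $n$-pairs whose two points are still unmatched.
By local finiteness, every $(x,y)\in\Phi\times\Psi$ with $y-x\in V$ is an $n$-pair for
some $n$. So in the end at least one of $x$ and $y$ is matched.

The unmatched points of $\Phi$ and of $\Psi$ form ergodic point processes, and they
have the same intensity by \eqref{e:mtp}. Suppose that this intensity is positive.
Since $V$ contains arbitrarily large discs, almost surely $z+V$ contains an unmatched
point of $\Psi$ for every rational $z$. Every translate of $V$ contains a rational
translate, so the same holds for all $z$. Taking for $z$ an unmatched point of $\Phi$
gives a contradiction. Hence the matching is perfect.
\end{proof}

\begin{example}\label{ex:others}\rm
Let the norm be Euclidean. By Theorem \ref{t:criterion}, a Poisson process has no
stationary minimal matching with an independent stationary lattice or with an
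independent Ginibre process. Two independent Ginibre processes do have one, since
their spectral density vanishes quadratically at the origin.
\end{example}

\begin{example}[Fair partitions]\label{ex:fair}\rm
Let $\Phi$ be a Poisson process of unit intensity. Given real weights $w(x)$,
$x\in\Phi$, consider the additively weighted Voronoi cells
\begin{align*}
Q(x):=\{y\in\R^2:|y-x|+w(x)\le|y-x'|+w(x')\text{ for all }x'\in\Phi\}.
\end{align*}
There is no choice of weights for which these cells form a stationary partition of
the plane, up to null sets, into cells of unit area. Indeed, summing the defining
inequalities along a cycle shows that the transport which spreads each $x\in\Phi$
uniformly over $Q(x)$ would be minimal. This contradicts Theorem \ref{t:criterion}
with $\Psi=\lambda_2$.
\end{example}

\section{Optimal matchings of finite samples}\label{sec:finite}

Let $X_1,\ldots,X_n,Y_1,\ldots,Y_n$ be independent and uniformly distributed in
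$[0,\sqrt n]^2$, and let $\tau_n$ be a permutation that minimizes
$\sum_i\|Y_{\tau(i)}-X_i\|$. Theorem \ref{t:poisson} shows that the typical edge length
is not tight. In fact no positive fraction of the edges remains bounded.

\begin{theorem}\label{t:finite}
Let the norm be strictly convex. Then, for every $K>0$,
\begin{align*}
\lim_{n\to\infty}\frac1n\,\BE\,\#\{i\le n:\|Y_{\tau_n(i)}-X_i\|\le K\}=0.
\end{align*}
\end{theorem}
\begin{proof}
The optimal matching satisfies \eqref{e:minimal}, so it has a potential by the first
step of Appendix \ref{app:potential}. Move the origin to an independent uniform point
of the square. Denote the shifted samples, matching and potential by
$\Phi_n,\Psi_n,T_n$ and $u^n$, where $u^n(0)=0$. These quadruples are tight with respect
to vague convergence of the measures and locally uniform convergence of the functions.
Let $(\Phi,\Psi,T,u)$ be a subsequential limit. Then $\Phi$ and $\Psi$ are independent
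Poisson processes of unit intensity. As in the proof of Lemma \ref{l:existence}, the
limit law is stationary. So on the canonical space $u$ is an invariant Lipschitz
function; let $m$ be its mean slope. We claim that $T=0$ almost surely.

By Skorokhod's representation we may assume almost sure convergence. Then $T$ is a
partial matching of $\Phi$ and $\Psi$, and $u$ satisfies \eqref{e:potential}. Suppose
that a point $x$ of $\Phi$ or $\Psi$ is unmatched. Then the partners of the points
approximating $x$ tend to infinity. A potential is affine with slope one along every
edge. Passing to a subsequence of the directions of these edges, we find a vector $e$
with $\|e\|=1$ and
\begin{align}\label{e:ray}
|u(x+te)-u(x)|=t,\qquad t\ge0.
\end{align}
For $A,r>0$ this gives $|u_r(x+Are)-u_r(x)|\ge(A-c)r$. So $\|\nabla u_r\|_*\ge1-c/A$
somewhere on the segment from $x$ to $x+Are$. Along a suitable sequence of radii, the
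convergence in Lemma \ref{l:slope} (i) holds almost surely for all values of the
constant there. It follows that $\|m\|_*\ge1-c/A$ for all $A$. Thus, almost surely,
\eqref{e:ray} implies $\|m\|_*=1$.

Consequently $T$ is a perfect minimal matching on the invariant event
$F:=\{\|m\|_*<1\}$. Suppose that $\BP(F)>0$. Under $\BP(\cdot\mid F)$ the law of
$(\Phi,\Psi)$ is stationary and absolutely continuous with respect to its original
law. The latter is ergodic, so the two laws agree. This contradicts Theorem
\ref{t:poisson}. Hence $\|m\|_*=1$ almost surely. By Lemma \ref{l:slope} (ii) all edges
of $T$ are parallel, and by Lemma \ref{l:position} there is at most one of them.
Stationarity gives $T=0$, as claimed.

Therefore $N_n:=T_n(\{(x,y):x\in C,\|y-x\|\le K\})$ tends to zero in probability. It is
bounded by $\Phi_n(C)$, whose second moment is bounded, so $\BE N_n\to0$. Finally,
$\BE N_n$ differs from the expected fraction in the theorem only through the points
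within distance one of the boundary of the square, that is, by $O(n^{-1/2})$.
\end{proof}

\appendix
\section{Appendix: Invariant potentials}\label{app:potential}

The first step of the following proof is the classical construction of Rockafellar and
R\"uschendorf; see \cite[Chapter 5]{Villani09}. The second step is an averaging argument
of the kind used for Busemann functions in first-passage percolation \cite{DH14}.

\begin{proof}[Proof of Proposition \ref{p:potential}]
The event that \eqref{e:minimal} holds is invariant and has probability one. We work on
this event and put $u:=0$ elsewhere.

{\em Step 1.} For $a,b\in\R^2$ let $\rho(a,b)$ be the infimum of $\|b-a\|$ and of all sums
\begin{align*}
\|y_1-a\|+\sum_{i=1}^{n-1}\|y_{i+1}-x_i\|+\|b-x_n\|-\sum_{i=1}^n\|y_i-x_i\|,
\end{align*}
where $n\in\N$ and $(x_1,y_1),\ldots,(x_n,y_n)\in\supp T$. Since
$\|y_1-a\|+\|a-x_n\|\ge\|y_1-x_n\|$, it follows from \eqref{e:minimal} that
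$\rho(a,a)=0$. So $\rho$ is finite and $1$-Lipschitz in each argument. Let
$(x,y)\in\supp T$. Appending this pair to a chain from $a$ to $y$ gives a chain from $a$
to $x$, whence $\rho(a,x)\le\rho(a,y)-\|y-x\|$. By the Lipschitz property equality holds.
Thus $\rho(a,\cdot)$ is a potential for every $a$.

For $\|b-a\|\ge t$, the event $\{\rho(a,b)<t\}$ says that some power $T^{\otimes n}$
charges a given open set. Hence $\rho$ is measurable. By invariance of $T$ it satisfies
$\rho(\theta_z\omega,a,b)=\rho(\omega,a+z,b+z)$.

{\em Step 2.} Convex combinations of potentials are potentials, and so is
\begin{align*}
u^{(n)}(x):=\frac1{\lambda_2(B_n)}\int_{B_n}\big(\rho(a,x)-\rho(a,0)\big)\,\md a.
\end{align*}
For all $\omega$, $x$ and $z$ we have
\begin{align}\label{e:folner}
\big|u^{(n)}(\theta_z\omega,x)-u^{(n)}(\omega,x+z)+u^{(n)}(\omega,z)\big|
\le\|x\|\,\frac{\lambda_2(B_n\triangle(B_n+z))}{\lambda_2(B_n)},
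\end{align}
and the right-hand side tends to zero as $n\to\infty$. Since $|u^{(n)}(x)|\le\|x\|$, the
sequence is bounded in the Hilbert space $L^2(\BP\otimes e^{-|x|}\md x)$. By weak
compactness and Mazur's lemma there are finite convex combinations $w^{(n)}$ of the
$u^{(k)}$, $k\ge n$, that converge almost everywhere. They are $1$-Lipschitz, so the
event $\Omega_0$ that $w^{(n)}(x)$ converges for every $x$ has probability one. By
\eqref{e:folner}, $\Omega_0$ is invariant and the limit $u$ satisfies \eqref{e:cocycle}
on $\Omega_0$. As a pointwise limit of potentials, $u$ is a potential there. We put
$u:=0$ outside $\Omega_0$.
\end{proof}

\end{document}
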